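\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{co}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mR}{\mathsf{R}}
\newcommand{\mU}{\mathsf{U}}
\newcommand{\mV}{\mathsf{V}}
\newcommand{\mL}{\mathsf{L}}
\newcommand{\mM}{\mathsf{M}}

\begin{document}

\title{Distributed Compression with Helpers: One Source, No Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study min-cost compression of correlated sources for a terminal that wants only one of them, the others acting as helpers. When all sources are wanted, the optimum is a linear program over the Slepian-Wolf polytope. Our main result is that with three helpers there is a \emph{single} instance, with finite alphabets, rational probabilities and linear costs, whose optimal cost is a non-computable real number. No single-letter or finite-letter formula gives this cost, even a formula designed for this instance alone, and every effective method of proving converses misses it by a positive amount. More precisely, the Turing degrees of optimal costs are exactly the computably enumerable degrees. The construction also gives one two-encoder source whose rate-distortion function is not computable. There are two main steps. First, we combine the undecidable tests from the refutation of the Aldous-Lyons conjecture into one local optimization problem, whose value has a digit for every Turing machine. Second, we transfer that value exactly to a compression problem, by showing that near-optimal codes for multiplication in a certain nonabelian group must contain permutations of the block. The main tools in the second step are the polynomial Freiman-Ruzsa theorem and the rigidity of alternating forms.
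\end{abstract}

\section{Introduction}

A node in a network often holds data that a user does not want, but that is correlated with data the user does want. Buying a description of it may then be cheaper than buying the wanted data outright. To say what a selfish user will do, or how much such behavior costs society, one first has to know the cheapest way of meeting the user's demand.

Ramamoorthy, Roychowdhury and Singh \cite{RRS} analyzed selfish compression over networks when each terminal wants every source. Their optimality conditions and price of anarchy bounds rest on the explicit form of the Slepian-Wolf polytope. They propose two continuations: replacing this polytope by the rate regions of other multiterminal problems, and allowing terminals that want only some of the sources. The simplest case of the latter has one terminal, one wanted source and direct edges. This is source coding with helpers, whose rate region has been sought since the 1970s.

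One may hope for a single formula that covers all sources. A much more modest hope is that every source has \emph{some} formula, perhaps with its own auxiliary variables, block length and algebraic structure. Undecidability of a family of instances would not contradict the modest hope, since every member of such a family can have a rational optimum. In this work we show that the modest hope is false.

\subsection{Our Results}

\begin{itemize}
\item[i)] \textit{One instance with a non-computable optimum.} For every computably enumerable (c.e.) set $\cA$ we construct an instance with three helpers whose optimal cost is exactly
\[
\gamma'-\theta\sum_{k\in\cA}4^{-s_k},
\]
where $\gamma'$ is a computable real, $\theta>0$ is rational and $s_1<s_2<\cdots$ is computable (Theorem \ref{main}). For the halting set, the digits of this one number decide whether any given program halts. Every optimal cost has c.e.\ degree, so this determines the possible Turing degrees completely.

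\item[ii)] \textit{No formula and no complete converse method for a fixed source.} On that instance, the lower bounds produced by any sound algorithm stay a positive distance below the optimum (Corollary \ref{noformula}). With only two encoders, we obtain a fixed source whose rate-distortion function has a corner at a non-computable point (Corollary \ref{two}).

\item[iii)] \textit{A single local rule for all machines.} We construct one local constraint on finite systems of partial permutations whose best density of rewarded points is non-computable, and for which each violation gains only a bounded reward (Theorem \ref{universal}). This may be of use outside information theory.
\end{itemize}

\subsection{Background and Related Work}

Slepian and Wolf \cite{SW} solved the case in which all sources are wanted, and Wyner \cite{Wy} and Ahlswede and K\"orner \cite{AK} solved the case of one helper. K\"orner and Marton \cite{KM} showed that two helpers can gain by using the same linear code. Their scheme was combined with random coding in \cite{AH} (see \cite{TW} for recent progress) and extended to abelian groups in \cite{KP}. Our optimal codes are a nonabelian version of it. For lossy coding with two encoders, the Berger-Tung inner bound \cite{Be} is known not to be tight \cite{WKA}.

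K\"orner \cite{Ko} raised the question of what should count as a single-letter solution. Li proved that solvability of network coding instances is undecidable \cite{Li1}, and gave characterizations of capacity regions in a first-order language with unbounded auxiliary variables \cite{Li2}. Such characterizations need not be computable, so they do not conflict with our results. Capacity is known to be uncomputable over families of channels with memory \cite{EP,BSP}, and Agarwal \cite{Ag} speculated that memoryless networks also lack finite-letter characterizations. We know of no earlier finite memoryless source whose optimum is itself non-computable. The passage from families to single instances has a precedent in symbolic dynamics, where the uncomputability of entropy \cite{HKC} was followed by the realization theorem of Hochman and Meyerovitch \cite{HM}. Their idea of running computations at prescribed densities underlies Section \ref{sec:rule}.

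We use two deep results. One is the undecidability of subgroup tests \cite{BCLV,BCV}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP}. The other is Marton's conjecture in bounded torsion, proved by Gowers, Green, Manners and Tao \cite{GGMT}. Three of our lemmas adapt known ideas. Lemma \ref{comm} uses Tao's entropic Balog-Szemer\'edi-Gowers coupling \cite{Tao} in the spirit of the symmetry argument of \cite{GT}. Lemma \ref{bil} is a form of the known comparison of slice rank with analytic rank, and its proof is close to Lampert's \cite{La}. Lemma \ref{rigid} is a robust version of Mekler's recovery of a graph from a nilpotent group \cite{Me}.

\section{The Model}

Logarithms are to base $2$. Constants in $O(\cdot)$ may depend on the fixed rule or instance, but never on the size $n$ or on the code.

\subsection{Min-Cost Compression with Helpers}

An \emph{instance} consists of finite memoryless sources $X_0,\dots,X_m$ with a rational joint distribution, and positive rational prices $c_0,\dots,c_m$. Each source is encoded separately and has its own edge to the terminal, which must recover $X_0^n$ with error probability tending to zero. Let $\mathcal R$ be the closure of the set of achievable rate vectors, and put
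\[
\OPT=\min_{R\in\mathcal R}\ \sum_i c_iR_i .
\]
This is the min-cost problem of \cite{RRS} on a direct network with linear edge costs, with $\mathcal R$ in place of the Slepian-Wolf polytope. As there is one terminal, it is also that terminal's best response problem. The following description is standard.

\begin{lemma}\label{multi}
With $f_i$ ranging over functions of $X_i^n$,
\[
\OPT=\inf_n\ \min_{f_1,\dots,f_m}\ \frac1n\Big[\sum_{i\ge1}c_iH(f_i)+c_0H(X_0^n|f_1,\dots,f_m)\Big].
\]
Hence the set of rationals greater than $\OPT$ is c.e., and $\OPT$ has c.e.\ Turing degree.
\end{lemma}
\begin{proof}
Fano's inequality gives the lower bound. For the upper bound, repeat the $f_i$ on many blocks, compress their outputs to their entropies, and send $X_0$ by Slepian-Wolf coding. For each $n$ the minimum runs over finitely many partitions and is computable. Finally, a real number is Turing equivalent to the set of rationals above it.
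\end{proof}

\subsection{Local Rules}

\begin{defn}
A \emph{structure} of size $n$ is a finite list of partial injections of $[n]$. Each word in these maps and their inverses is again a partial injection. A \emph{rule} is a Boolean combination of finitely many statements ``$w$ fixes $z$'' about a point $z$. A point at which the rule fails is a \emph{defect}.
\end{defn}

Rules can say that $w(z)$ is defined, that $w(z)=w'(z)$, or that some other rule holds at $w(z)$. They can also refer to \emph{labels}, a label being the set of fixed points of an extra map. We repeatedly use one consequence of injectivity:
\begin{equation}\label{count}
\text{for each word $w$ and each set $B$, at most $|B|$ points $z$ have $w(z)\in B$.}
\end{equation}

\begin{theo}[Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}]\label{bclv}
There is an algorithm that takes a Turing machine and outputs a rule and a rational $\lambda>0$ with the following properties. If the machine halts, some nonempty structure consisting of permutations has no defects. Otherwise every structure of size $n$ consisting of permutations has at least $\lambda n$ defects.
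\end{theo}

This is \cite[Theorem 1.1]{BCV} combined with the reduction from tailored games to subgroup tests in \cite{BCLV}. The rule is the conjunction of the challenges that have positive probability in the test.

\section{Some Properties of Approximate Subgroups}

This section collects the tools that will turn entropy inequalities into permutations. For independent random variables in a finite abelian group, the Ruzsa distance is $d[A;B]=H(A-B)-\frac12H(A)-\frac12H(B)$. It is nonnegative and satisfies the triangle inequality. Let $U_K$ be uniform on $K$.

\begin{theo}[{\cite[Theorem 1.3]{GGMT}}]\label{pfr}
In a finite abelian group in which $4g=0$ for all $g$, any $A,B$ admit a subgroup $K$ with $d[A;U_K],\,d[B;U_K]\le C\,d[A;B]$, where $C$ is absolute.
\end{theo}

\begin{lemma}\label{cpfr}
Let $A$ take values in such a group, let $(A',M')$ be an independent copy of a pair $(A,M)$, and suppose $H(A-A'|M,M')\le H(A|M)+\eta$. Then there is a subgroup $K$ such that, up to errors $O(\eta)$ and for every homomorphism $\pi$,
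\[
H(A\bmod K|M)=0,\qquad H(\pi A|M)=\log|\pi K|,\qquad H(A|\pi A,M)=\log|K\cap\ker\pi| .
\]
\end{lemma}
\begin{proof}
The average distance between two of the conditional laws $A_M$ is at most $\eta$. So one of them, $B$, has $\E\, d[A_M;B]\le\eta$. Theorem \ref{pfr} gives $K$ with $d[B;U_K]=O(\eta)$, and then $\E\, d[A_M;U_K]=O(\eta)$. For any $A$, both $H(A\bmod K)$ and $|H(A)-\log|K||$ are at most $2d[A;U_K]$. This gives the first claim and $H(A|M)=\log|K|+O(\eta)$. The first claim implies the upper bounds in the other two. Their left sides add up to $H(A|M)$ and their right sides to $\log|K|$, so the lower bounds follow.
\end{proof}

\begin{lemma}\label{comm}
Let $W$ be a central subgroup of a finite group $\Gamma$ with $\Gamma/W$ abelian, and let $\omega$ be the commutator pairing on $\Gamma/W$. Let $K\le\Gamma/W$ and $k=\log|K|$. Suppose that $A,B\in\Gamma$ are independent, that their images $\bar A,\bar B$ are each supported on a coset of $K$, and that
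\[
H(\bar A),\,H(\bar B)\ge k-\eta,\qquad H(AB)\le k+\eta .
\]
Then $\omega(s,t)$ is trivial for at least a $2^{-42\eta}$ fraction of the pairs $(s,t)\in K^2$.
\end{lemma}
\begin{proof}
Translate $A$ on the left and $B$ on the right so that $\bar A,\bar B\in K$. Both $H(A)$ and $H(B)$ lie within $\eta$ of $k$. Let $(A_1,B_1)$ and $(A_2,B_2)$ be conditionally independent copies of $(A,B)$ given $AB$. Their joint entropy is at least $3k-5\eta$. Therefore $H(A_1,A_2)\ge2k-6\eta$ and $H(\bar A_1,\bar A_2)\ge2k-10\eta$.

Put $Q=A_1^{-1}A_2=B_1B_2^{-1}$. By submodularity,
\[
H(Q)\le H(A_1,A_2)+H(B_1,B_2)-H(A_1,B_1,A_2,B_2)\le k+9\eta .
\]
Put $Q'=A_1A_2^{-1}$ and let $B'$ be a fresh copy of $B$. Each of the pairs $(A_1,A_2)$ and $(A_1B',A_2B')$ determines $Q'$, and together they determine $B'$. So submodularity gives $H(Q')\le2H(AB)-H(B)\le k+3\eta$.

Both $Q$ and $Q'$ determine $t=\bar A_2-\bar A_1$, and $H(t)\ge k-10\eta$. Hence $H(Q|t)+H(Q'|t)\le32\eta$. Since $Q'Q=\omega(\bar A_1,t)^{\pm1}$, we get $H(\omega(\bar A_1,t)|t)\le32\eta$. Let $K_t$ be the kernel of $\omega(\cdot,t)$ on $K$. By Jensen's inequality,
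\[
2k-10\eta\le H(\bar A_1,t)\le H(t)+32\eta+\E\log|K_t|\le32\eta+\log\sum_{t\in K}|K_t|. \qedhere
\]
\end{proof}

\begin{lemma}\label{bil}
Let $\omega:K\times K\to W$ be an alternating bilinear map of finite $\F$-spaces that vanishes on at least a $2^{-d}$ fraction of pairs. Then there is a subspace $K'$ of codimension at most $10d$ such that $\omega(K',K')$ spans at most $8d$ dimensions.
\end{lemma}
\begin{proof}
Let $r(s)=\rk\omega(s,\cdot)$, and draw $(s,t)$ uniformly from the zero set. Given $t$, the vector $s$ is uniform on the kernel of $\omega(\cdot,t)$. Thus $2\dim K-d\le H(s,t)\le2\dim K-\E r(t)$. So $\E r(t)\le d$, and likewise $\E r(s)\le d$. Fix $t$ with $r(t)+\E[r(s)|t]\le2d$, and let $K_1$ be the kernel of $\omega(\cdot,t)$. It has codimension at most $2d$. Averaging $r(s)\le r(s')+r(s+s')$ over $s'\in K_1$ shows that $r\le4d$ on $K_1$.

It now suffices to show that a linear space of maps of maximum rank $\rho$ sends some subspace of codimension at most $2\rho$ into a subspace of dimension at most $2\rho$. Take a member $J$ of rank $\rho$. Any member $J'$ induces a map $\ker J\to W/\operatorname{im}J$, of rank $\rho'$ say. In suitable bases, $J$ and $J'$ have corresponding submatrices
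\[
\begin{pmatrix}I_\rho&0\\0&0\end{pmatrix},\qquad \begin{pmatrix}a&b\\c&e\end{pmatrix}
\]
with $e$ invertible of size $\rho'$. Put $S=a-be^{-1}c$. Then $J'$ and $J'+J$ have ranks at least $\rho'+\rk S$ and $\rho'+\rk(S+I)$. Since $\rk S+\rk(S+I)\ge\rho$, we have $\rho'\le\rho/2$. Apply induction to the induced maps.
\end{proof}

Let $\Theta=(V,E)$ be the complete graph on four vertices with its edges replaced by paths of lengths $2,3,4,5,6,\ell$, where $\ell\ge7$. It is connected, has minimum degree two, has no cycle of length below five, and has no nontrivial automorphism. It can have as many vertices as we wish.

\begin{lemma}\label{rigid}
Let $\Omega$ be a finite set and let $L\subseteq\F^{V\times\Omega}$ be a subspace of codimension at most $d$, with coordinate forms $x_{a,\alpha}$. Let $y_{a,\alpha}$ be arbitrary linear forms on $L$. Consider the spaces of alternating forms on $L$
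\[
\cD=\langle x_{a,\alpha}\wedge x_{b,\alpha}:ab\in E,\ \alpha\in\Omega\rangle,\qquad
\cS=\langle y_{a,\alpha}\wedge y_{b,\alpha}:ab\in E,\ \alpha\in\Omega\rangle .
\]
If $\dim(\cD+\cS)\le\dim\cS+d$, then there are a permutation $P$ of $\Omega$ and a subspace $L'\subseteq L$ of codimension $O(d)$ on which $y_{a,\alpha}=x_{a,P\alpha}$ for all $a,\alpha$.
\end{lemma}
\begin{proof}
Call the generators of $\cS$ \emph{supplies}, and call the coordinates with a given $\alpha$ a \emph{block}. The hypothesis on dimensions survives restriction to a subspace. Also, on any subspace of codimension $d'$, the coordinates outside some $d'$ blocks are linearly independent. So $\dim\cD\ge|E|(|\Omega|-d)$, while $\dim\cS\le|E||\Omega|$. Hence $O(d)$ supplies span $\cS$ modulo $\cD$. Restrict to a subspace $L_1$, of codimension $d_1=O(d)$, on which one factor of each of these vanishes. On $L_1$, every supply is the restriction of a linear combination of the forms $x_{a,\alpha}\wedge x_{b,\alpha}$ on the whole space. Fix such a combination for each supply.

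\emph{Each supply uses one block.} Choose supplies greedily, as long as the next one involves at least two blocks not involved before. Suppose $j$ are chosen and they involve the set $B$ of blocks, so $|B|\ge2j$. Over an infinite extension field, a generic linear combination of them is nonzero on every block in $B$. Its rank is at least $2|B|$ on the whole space, and so at least $2|B|-2d_1$ on $L_1$. On $L_1$ it is a sum of $j$ wedges, so its rank is at most $2j\le|B|$. Thus $|B|\le2d_1$. Let $L_2\subseteq L_1$ be the subspace on which all blocks in $B$ vanish. On $L_2$ every supply lies in the span of the forms of a single block.

Choose $\Omega_0$, omitting $O(d)$ blocks, whose coordinates are independent on $L_2$. On $L_2$ we still have $\dim\cS\ge|E||\Omega|-O(d)$. Fix a basis of $\cS$ consisting of supplies. At most $|E|$ of its members belong to any one block. So for all but $O(d)$ indices $\alpha$, every supply with index $\alpha$ is in this basis and belongs to a block of $\Omega_0$. Fix such an $\alpha$ and write $y_a=y_{a,\alpha}$.

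\emph{Recovering the graph.} View the coordinates in $\Omega_0$ as the vertices of disjoint copies of $\Theta$. If a wedge of two linear forms is supported on edges, then its support has no two disjoint edges, since the Pl\"ucker relation would give a $4$-cycle. Now fix $a\in V$. The space $y_a\wedge\langle y_b:ab\in E\rangle$ has dimension at least two and consists of such wedges. The union of their supports has no two disjoint edges either, because a vector space is not a union of two proper subspaces. There are no triangles, so this union is a star. Let $\phi(a)$ be its center.

For two neighbors $b,b'$ of $a$, the distinct planes $\langle y_a,y_b\rangle$ and $\langle y_a,y_{b'}\rangle$ both contain $x_{\phi(a)}$. Hence $y_a=x_{\phi(a)}$. It follows that $\phi$ maps the edges of $\Theta$ injectively to edges. By connectivity and counting, $\phi$ is an isomorphism onto one copy $P\alpha$, and by asymmetry $\phi(a)=(a,P\alpha)$.

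Independence of the supplies makes $P$ injective where it is defined. Extend it to a permutation and impose the remaining $O(d)$ equations.
\end{proof}

\section{A Single Rule for All Machines}\label{sec:rule}

Theorem \ref{bclv} gives a different rule for each machine, with a gap $\lambda$ that shrinks as the machine grows. In this section we run all these rules inside one. We first bound the number of maps.

\begin{lemma}\label{three}
Theorem \ref{bclv} holds with rules that use only three permutations $\mathsf a,\mathsf b,\mathsf c$.
\end{lemma}
\begin{proof}
Suppose the given rule uses $g_0,\dots,g_{r-1}$, with words of total length $\ell$. Put $\hat g_i=\mathsf a^{-i}\mathsf b\mathsf a^i$, and call a point marked if $\mathsf c$ fixes it. The new rule says that one of $z,\mathsf az,\dots,\mathsf a^{r-1}z$ is marked, and that if $z$ is marked, then every $\hat g_iz$ is marked and the old rule holds at $z$ for the $\hat g_i$.

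Given a solution of the old rule on a set $X$, we may assume $|X|\ge2$ by taking two copies. On $X\times\mathbb Z_r$ let $\mathsf a(x,i)=(x,i+1)$ and $\mathsf b(x,i)=(g_ix,i)$, and let $\mathsf c$ fix exactly $X\times\{0\}$. This has no defects.

Conversely, a structure of size $n$ with $b$ defects has at least $(n-b)/r$ marked points. Changing each $\hat g_i$ at no more than $b$ of them makes it a permutation of the marked set. By (\ref{count}), the old rule then has at most $(\ell+1)b$ defects on that set. If the machine does not halt, this gives $b\ge\lambda n/(r(\ell+2))$.
\end{proof}

\begin{theo}\label{universal}
For every c.e.\ set $\cA$ of positive integers there are a rule with a label ``rewarded'', an integer $\kappa\ge1$ and a computable sequence $s_1<s_2<\cdots$ of positive integers such that
\[
\nu=\frac4\kappa\sum_{k\in\cA}4^{-s_k}
\]
has the following two properties.
\begin{enumerate}
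\item[(a)] A structure of size $n$ with $b$ defects has at most $\nu n+O(b)$ rewarded points.
\item[(b)] There are structures without defects whose fraction of rewarded points is arbitrarily close to $\nu$, and one in which that fraction is zero.
\end{enumerate}
\end{theo}

The idea is as follows. A rectangle of width $s_k$ simulates one point of the test for ``$k\in\cA$''. Each rectangle needs a permit, and permits of length $s$ have density $O(2^{-s})$. So no value of $k$ can take over the space meant for the others. Each rectangle earns only $2^{1-s}$ of a reward. This exponential discount outweighs the polynomial number of rectangles that a defect can corrupt.

\begin{proof}
Apply Lemma \ref{three} to a machine that halts exactly when $k\in\cA$. This gives a rule $\mathcal T_k$ and a gap $\lambda_k$, both computable from $k$.

\medskip\noindent\textbf{Programs.} A program is run at a point $x$. It has a register holding a word, initially empty, and a flag, initially off. An instruction $g\in\{\mathsf a,\mathsf b,\mathsf c\}^{\pm1}$ multiplies the register on the left by $g$. The instruction \textsc{fix} turns the flag on if the register fixes $x$, and \textsc{move} turns it on if the register does not. The instruction \textsc{check} requires the flag to be on and then turns it off. These last three instructions also empty the register. The instruction \textsc{idle} does nothing.

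Let $\Pi_k$ be the following program. For each truth assignment to the statements of $\mathcal T_k$ that violates $\mathcal T_k$, load the words one at a time, follow each by \textsc{move} if the assignment says it fixes the point and by \textsc{fix} otherwise, and finish with \textsc{check}. All checks succeed exactly when $\mathcal T_k$ holds at $x$.

Take a one-tape machine that writes $\Pi_1,\Pi_2,\dots$ in turn, and let $s_k$ be the time at which it completes $\Pi_k$. By inserting delays, assume $s_k\ge1/\lambda_k$. Let $\mathfrak M$ be a machine that starts on a blank tape of $s$ cells with marked ends and simulates $s$ steps of the first machine. It rejects unless $s=s_k$ for some $k$. In that case it emits $\Pi_k$, one instruction at a time, by spending one step on the leftmost cell in a state named after the instruction. It then accepts on the leftmost cell. The number $t(s)$ of configurations in its run is bounded by a polynomial in $s$.

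\medskip\noindent\textbf{The rule.} The $\mR$-\emph{length} of $z$ is the number of terms in $z,\mR z,\mR^2z,\dots$ before the sequence becomes undefined, and is infinite on a cycle. We say that $\mM$ \emph{carries} $\mR$ to $\mR'$ if, at each $z$ in the domain of $\mM$, either $\mR z$ and $\mR'\mM z$ are both undefined, or $\mM\mR z$ and $\mR'\mM z$ are defined and equal. This is a local condition. If the $\mR$-path from such a $z$ is finite and has no defects, then the $\mR'$-length of $\mM z$ equals the $\mR$-length of $z$. Our rule is the conjunction of four groups of conditions.

\begin{itemize}
\item \textit{Rectangles.} A point may have a cell label, recording a tape symbol, possibly a state, and whether it is a left, right or bottom cell. A cell is a right cell exactly when $\mR$ is undefined there. A \emph{corner} is a left bottom cell; it is blank and holds the initial state. The $\mR$-successor of a bottom cell is a blank bottom cell that is not a left cell and holds no state. The map $\mU$ carries $\mR$ to $\mR$. It is defined at a left cell exactly when that cell does not hold the accepting state. No cell holds the rejecting state. If $\mU$ is defined at a cell $z$, then $\mU z$ has the label that one step of $\mathfrak M$ prescribes from the labels of $z$, $\mR z$ and (unless $z$ is a left cell) $\mR^{-1}z$.

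\item \textit{Execution.} At every left cell, $\mathsf a,\mathsf b,\mathsf c$ and their inverses are defined and preserve the cell label. All six carry $\mU$ to $\mU$. The instruction of a left cell is the one named by its state, or \textsc{idle} if there is none. A map $\mV$ is defined at left cells and fixes the corners. At a left cell $z$ where $\mU$ is defined,
\[
\mV\mU z=\begin{cases}\mU g\mV z&\text{if the instruction is a letter }g,\\ \mU\mV z&\text{if it is \textsc{idle}},\\ \mU z&\text{otherwise.}\end{cases}
\]
A flag label is off at corners. It is updated from $z$ to $\mU z$, and checked, as in a program, with ``$\mV z=z$'' in place of ``the register fixes $x$''.

\item \textit{Permits.} There is a label ``permit'' and a map $\mR_1$. At a permit where $\mR_1$ is undefined, maps $\mM_1,\dots,\mM_\kappa$ are all defined. These maps have disjoint images. At a permit $z$ where $\mR_1$ is defined, $\mL_0\mR_1z$ and $\mL_1\mR_1z$ are permits. The maps $\mL_0,\mL_1$ carry $\mR_1$ to $\mR_1$ and have disjoint images. A map $\mathsf D$ carries $\mR$ to $\mR_1$ and sends every corner to a permit.

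\item \textit{Claims.} There is a label ``claim'' and a map $\mR_2$. At every claim $z$, either $\mathsf Cz$ is a corner, or $\mR_2^{-1}\mL_2z$ and $\mR_2^{-1}\mL_3z$ are both claims. The map $\mathsf C$ carries $\mR_2$ to $\mR$. The maps $\mL_2,\mL_3$ carry $\mR_2$ to $\mR_2$ and have disjoint images. A point is rewarded exactly when it is a claim at which $\mR_2$ is undefined.
\end{itemize}

Disjointness of images is checked at the image point. Choose $\kappa\ge8$ with $\sum_s s\,t(s)2^{1-s}\le\kappa$.

\medskip\noindent\textbf{Proof of (a).} Let $N_s,P_s,Q_s$ count the corners, permits and claims of length $s$, measured along $\mR,\mR_1,\mR_2$ respectively. By (\ref{count}), all but $sb$ of each kind have no defect on their path. Disjointness of images therefore gives
\[
P_1\le n/\kappa+2b,\qquad 2\big(P_{s+1}-(s+1)b\big)\le P_s+b,\qquad N_s\le P_s+sb .
\]
Consequently
\begin{equation}\label{budget}
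N_s\le2^{1-s}n/\kappa+O(sb).
\end{equation}
In the same way $Q_s\le sb+N_s+(Q_{s+1}+b)/2$. Since $Q_s\le n$, iteration gives
\begin{equation}\label{claims}
Q_1\le\sum_s2^{1-s}N_s+O(b).
\end{equation}

Let $x$ be a corner of length $s$. For all but $s\,t(s)b$ such corners, none of the points $\mR^i\mU^jx$ with $i<s$ and $j<t(s)$ is a defect. By induction on $j$, these rows then reproduce the run of $\mathfrak M$ on $s$ cells. So $s=s_k$ for some $k$, and $x$ belongs to the set $\Omega_k$ of corners whose $\mU$-path has exactly the cell labels of the left column of that run.

Suppose $k\notin\cA$, and put $t=t(s_k)$. Call $x\in\Omega_k$ \emph{clean} if its $\mU$-path has no defect; at most $tb$ points are not clean. For clean $x$ and each letter $g$ we have $gx\in\Omega_k$ and $g\mU^jx=\mU^jgx$. Restrict $\mathsf a,\mathsf b,\mathsf c$ to partial injections of $\Omega_k$ and extend them to permutations of $\Omega_k$. These permutations and their inverses agree with the original maps at clean points.

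Let $w_j$, for $0\le j<t$, be the word in the register at height $j$. For all but $t^2b$ points $x\in\Omega_k$, every $w_jx$ is clean. For such $x$, induction gives $\mV\mU^jx=\mU^jw_jx$. The flags then follow $\Pi_k$ and all checks succeed, so $\mathcal T_k$ holds at $x$. Therefore $\lambda_k|\Omega_k|\le t^2b$, and $|\Omega_k|\le s_kt^2b$.

We have shown that $N_s\le2s\,t(s)^2b$ unless $s=s_k$ with $k\in\cA$. Use this bound in (\ref{claims}), and use (\ref{budget}) for the remaining $s$. As $t$ is polynomially bounded, $Q_1\le\nu n+O(b)$. There are at most $Q_1+b$ rewarded points.

\medskip\noindent\textbf{Proof of (b).} Take a nonempty finite $\cA'\subseteq\cA$, let $J=\max_{k\in\cA'}s_k$, and choose $n$ divisible enough for all the counts below. For $s\le J$, lay out $P_s=2^{1-s}n/\kappa$ disjoint $\mR_1$-paths of length $s$, each starting at a permit. Let $\mL_0,\mL_1$ copy each path of length $s+1$, without its first point, onto two different paths of length $s$, using each of the latter once. Let the $\mM_i$ send the permits of length one to $n$ distinct points.

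For $k\in\cA'$, lay out $N_{s_k}=P_{s_k}$ rectangles showing the accepting run, and set the other $N_s$ to zero. Index these rectangles by the points of disjoint copies of a defect-free structure for $\mathcal T_k$. Let $\mathsf a,\mathsf b,\mathsf c$ act on left cells through the index. Define $\mV$ and the flags by running $\Pi_k$, and let $\mathsf D$ copy the bottom rows onto permit paths.

Finally put $Q_{J+1}=0$, and lay out $Q_s=N_s+Q_{s+1}/2$ claim paths of length $s$. Copy $N_s$ of them onto bottom rows by $\mathsf C$. Copy each of the others, by $\mL_2$ and $\mL_3$, onto two paths of length $s+1$ without their first points.

Permits, rectangles and claims use different maps and labels, so they may share points. They occupy at most $4n/\kappa$, $n$ and $8n/\kappa$ points respectively. There are no defects, and $Q_1=(4n/\kappa)\sum_{k\in\cA'}4^{-s_k}$. The structure in which all maps are empty has no defects and no rewards.
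\end{proof}

\section{From Rules to Sources}

Fix the rule of Theorem \ref{universal}. We rewrite it as a system of matrix identities, and then build these identities into a finite group.

\subsection{Matrix Identities}

A \emph{partial permutation matrix} is a square matrix over $\F$ with at most one $1$ in each row and column.

\begin{lemma}\label{poly}
There are polynomials $p_0,\dots,p_t$ over $\F$ in noncommuting variables $A_1,\dots,A_m$ with the following properties.
\begin{enumerate}
\item[(a)] Every defect-free structure of size $n$ yields $n\times n$ partial permutation matrices with $p_j(A)=0$ for $j\ge1$, and with $p_0(A)$ the diagonal projection onto the unrewarded points.
\item[(b)] If $n\times n$ partial permutation matrices satisfy $\rk p_j(A)\le d$ for all $j\ge1$, then $\rk p_0(A)\ge(1-\nu)n-O(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each map take variables $B,B'$ and the identities $BB'B=B$ and $B'BB'=B'$. For each word $w$ of the rule, let $B_w$ be the corresponding monomial, with $B'$ standing for the inverse. Take variables $E_{w,0},\dots,E_{w,3}$ and the identities
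\[
E_{w,c}^2=E_{w,c},\qquad\sum_cE_{w,c}=1,\qquad(B_w-1)E_{w,0}=0,\qquad E_{w,c}B_wE_{w,c}=0\quad(c=1,2,3).
\]
For each truth assignment that violates the rule, with set of true words $F$, add
\[
\prod_{w\in F}E_{w,0}\prod_{w\notin F}(1-E_{w,0})=0 .
\]
These identities are $p_1,\dots,p_t$. Let $p_0=1-E_{w_0,0}$, where $w_0$ is the reward label.

For (a), let $E_{w,0}$ project onto the fixed points of $w$. Let the other three matrices be the classes of a proper $3$-coloring of the remaining paths and cycles of $w$.

For (b), each $p_j(A)$ has $O(1)$ nonzero entries in every row and column. The support of a column basis meets $O(d)$ rows, so only $O(d)$ columns are nonzero. Thus all identities hold on the basis vector $e_z$ for all but $O(d)$ points $z$. Consider the structure formed by the matrices $B$. The first two identities show that $B'$ and $B^{-1}$ differ at $O(d)$ points. By (\ref{count}), so do $B_w$ and $w$.

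Discard all these exceptional points. At any other $z$, injectivity and idempotence give $E_{w,c}e_z\in\{0,e_z\}$, and the value is $e_z$ for at least one $c$. The third and fourth identities then show that $E_{w,0}e_z=e_z$ exactly when $w$ fixes $z$. So the rule holds at $z$, and $p_0(A)e_z=e_z$ if $z$ is unrewarded. Now apply Theorem \ref{universal}(a).
\end{proof}

\subsection{The Group}

Choose $\Theta$ large enough to have a distinct vertex $(j,w)$ for every $j\in\{0,\dots,t\}$ and every suffix $w$ of a monomial of $p_j$, including the empty suffix. Let $\Lambda$ be the $\F$-space with coordinates $x_{a,k}$ and $y_{a,k}$, for $a\in V$ and $k\in[2m]$. Define linear forms on $\Lambda$ by
\[
o_{j,\emptyset}=x_{(j,\emptyset),1},\qquad o_{j,A_kw}=y_{(j,A_kw),k},\qquad \xi_j=\sum_{w\text{ a monomial of }p_j}o_{j,w}.
\]
For each vertex $a=(j,A_kw)$, call the forms $x_{a,k}+o_{j,w}$ and $x_{a,k'}$ $(k'\ne k)$ \emph{wires}.

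For a block of length $n$, put $\Omega=[2m]\times[n]$ and index the coordinates of $\Lambda^n$ by $V\times\Omega$. A permutation $P$ of $\Omega$ defines a subspace
\[
K_P=\{v\in\Lambda^n:\ y_{a,\alpha}=x_{a,P\alpha}\text{ for all }a,\alpha\}.
\]
It also defines partial permutation matrices $A_1,\dots,A_m$, where $(A_k)_{i,i'}=1$ exactly when $P(k,i)=(k,i')$. Every tuple of partial permutation matrices arises in this way, because $A_k$ can be completed to a permutation of $\{k,m+k\}\times[n]$. Apply each form to all $n$ letters. By induction on $w$, on the subspace of $K_P$ where all wires vanish,
\begin{equation}\label{eval}
\xi_j=p_j(A)\,z_j,\qquad\text{where the vectors $z_j=o_{j,\emptyset}\in\F^n$ can be chosen freely.}
\end{equation}

We now list \emph{central coordinates} $e$, each with a pair of linear forms $(\ell_e,\ell'_e)$ on $\Lambda$. Orient the edges of $\Theta$ arbitrarily.
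\begin{center}
\begin{tabular}{lll}
product demands & $(x_{a,k},x_{b,k})$ & for $ab\in E$, $k\in[2m]$\\
product supplies & $(y_{a,k},y_{b,k})$ & for $ab\in E$, $k\in[2m]$\\
linear demands & $(\xi_j,\xi_j)$ & for $1\le j\le t$\\
linear supplies & $(\xi,\xi)$ & for every wire $\xi$\\
the special coordinate & $(\xi_0,\xi_0)$ &
\end{tabular}
\end{center}
Let $G$ be the set of pairs $(v,c)$, with $v\in\Lambda$ and one bit $c_e$ for each central coordinate, under the product
\[
(v,c)(v',c')=\big(v+v',\ c+c'+(\ell_e(v)\ell'_e(v'))_e\big).
\]
This is a group. The square of $(v,c)$ is $(0,(\ell_e(v)\ell'_e(v))_e)$, and the commutator pairing has coordinates $\ell_e\wedge\ell'_e$. Thus squares see the linear forms $\xi$, while commutators see only the product coordinates.

\subsection{The Source}

For $z\in G$, let $S(z)$ consist of the $x$-coordinates and all the supply coordinates of $z$, and let $z_*$ be the special coordinate. Let $q\ge3$ be the number of values of $S$, and put $h=\log|G|-\log q$. Let $X,Y$ be uniform on $G$, and let $\sigma$ be a uniform permutation of the values of $S$, all three independent. Put $Z=XY$ and $\tau=\sigma(S(Z))$. The four sources are
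\[
X_0=T=(Z,\sigma),\qquad X_1=(X,\sigma),\qquad X_2=(Y,\tau),\qquad X_3=Z_* .
\]
The key $\sigma$ and the ciphertext $\tau$ reveal $S(Z)$ to the terminal, although neither encoder knows it. Put
\[
\gamma=H(T|X_2)+H(T|X_1)=(\log q!+h)+(\log q+h).
\]
From now on, these symbols denote blocks of $n$ independent letters.

\begin{lemma}\label{ach}
Given a defect-free structure of size $n$ with $u$ unrewarded points, there are functions $f(X_1)$ and $g(X_2)$ that have $n\gamma-2u$ bits in total and determine $T$, apart from the special bits at the unrewarded positions.
\end{lemma}
\begin{proof}
Choose $P$ realizing the matrices of Lemma \ref{poly}(a). On $K_P$, each product demand $x_{a,P\alpha}x_{b,P\alpha}$ equals the supply $y_{a,\alpha}y_{b,\alpha}$. By (\ref{eval}), the linear demands, and the form $\xi_0$ at rewarded positions, vanish on $K_P$ whenever the wires do. So they are linear functions of the wires on $K_P$.

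Hence the squares of all elements of $G^n$ lying over $K_P$ belong to a subspace $C_0$ of central coordinates of the following form. The supplies and the $u$ unrewarded special bits are arbitrary, and every other coordinate is a fixed linear function of the supplies. Modulo $C_0$, the preimage of $K_P$ has exponent two and is therefore a vector space. Taking a complement, we get a subgroup $K\le G^n$ that lies over $K_P$ and meets the central coordinates in $C_0$. Its order is $q^n2^u$, so its index is $2^{nh-u}$.

Let $f=(\sigma,XK)$ and $g=(\tau,KY)$. The terminal learns $S(Z)$ and the set $XKY$, which contains $Z$. Any other member of this set is $XkX^{-1}Z$ with $k\in K$. If it has the same value of $S$, then the $x$-coordinates of $k$ vanish, so $k\in C_0$. The supplies of $k$ then vanish too. So $k$ is supported on the unrewarded special bits.
\end{proof}

\section{Characterizing the Near-Optimal Codes}

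We next show that no code does better than those of Lemma \ref{ach}, with an error that is linear in its distance from the cut-set bound. Let $N\le G^n$ be the central subgroup of all demand coordinates, and let $N^*$ include the special coordinates as well. Write $x(X)$ for the $x$-coordinates of $X$.

\begin{prop}\label{key}
Let $F$ be any function on $G^n$, let $X,w$ be independent and uniform, and let $M=F(X)$. Put
\[
\eta=H(F(wX)|M,w)+I(M;x(X))+H(X|M,XN),\qquad\rho=H(X|M,XN^*).
\]
Then $\rho\ge(1-\nu)n-O(\eta)$.
\end{prop}
\begin{proof}
Write $\approx$ and $\lesssim$ for relations that hold up to an additive $O(\eta)$. Let $W=W_d\times W_s$ be the central subgroup of product demands and product supplies in $G^n$. The quotient $U=G^n/W$ is abelian of exponent dividing four. Let $T_d\le U$ be the subgroup of linear demands, and let $T^*$ include the special coordinates as well. Write $X=(u,c)$ with $u\in U$ and $c=(c_d,c_s)\in W$.

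\medskip\noindent\textbf{Two subgroups.} Let $(X',M')$ be an independent copy of $(X,M)$, and put $D=XX'^{-1}$. Then $D$ is uniform and independent of $X'$, so
\begin{equation}\label{doubling}
H(D|M,M')=H(D)+H(M,M'|D)-2H(M)\le H(X|M)+\eta .
\end{equation}
The $W$-part of $D$ is $c-c'$ plus a function of $(u,u')$. So the left side of (\ref{doubling}) is at least
\[
H(u-u'|M,M')+H(c-c'|M,u,M',u').
\]
These two terms are at least $H(u|M)$ and $H(c|M,u)$, whose sum is $H(X|M)$. Each therefore exceeds its lower bound by at most $\eta$. Lemma \ref{cpfr} gives $K_U\le U$ for $u$ given $M$, and $K_W\le W$ for $c$ given $(M,u)$. Since $(u\bmod T_d,\,c_s)$ determines $XN$, and $(u\bmod T^*,\,c_s)$ determines $XN^*$, that lemma yields
\begin{align}
\log|x(K_U)|&\approx H(x(X)|M)\approx|V||\Omega|,\label{t1}\\
\log|K_W\cap W_d|&\approx H(c|c_s,u,M)\approx0,\label{t2}\\
\log|K_U\cap T_d|+\log|K_W|&\approx H(X|u\bmod T_d,M)\lesssim\log|W_s|,\label{t3}\\
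\log|K_U\cap T^*|+\log|K_W|&\approx H(X|u\bmod T^*,M)\lesssim\log|W_s|+\rho.\label{t4}
\end{align}

\medskip\noindent\textbf{Commutators.} Let a tilde denote reduction modulo $K_W$, and put $k=\log|K_U|$. Conditioning on $X'$ shows that
\[
H(D|\tilde D,M,M')\ge H(X|\tilde X,M)=H(X|M)-H(\tilde X|M).
\]
With (\ref{doubling}), this gives $H(\tilde D|M,M')\lesssim H(\tilde X|M)\approx k$.

Now condition on values of $(M,u\bmod K_U)$ and $(M',u'\bmod K_U)$. Under this conditioning $\tilde X$ and $\tilde X'$ remain independent, and the three quantities
\[
k-H(u),\qquad k-H(u'),\qquad H(\tilde D)-H(u)
\]
are nonnegative. Their sum has mean $O(\eta)$. For some choice of values, Lemma \ref{comm} therefore applies to $\tilde X$ and $\tilde X'^{-1}$ in $G^n/K_W$. It shows that a $2^{-O(\eta)}$ fraction of the pairs in $K_U$ have their commutator in $K_W$.

Commutators depend only on the image $\bar K$ of $K_U$ in $\Lambda^n$. By Lemma \ref{bil}, there is $K'\subseteq\bar K$ of codimension $O(\eta)$ whose commutators span a space $\Sigma\subseteq W$ with $\dim(\Sigma+K_W)\lesssim\dim K_W$. By (\ref{t2}), $\dim(\Sigma\cap W_d)\approx0$.

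\medskip\noindent\textbf{The permutation.} Define $\cD$ and $\cS$ as in Lemma \ref{rigid}, using the forms $x,y$ on $K'$. The coordinate functionals on $\Sigma$ correspond to the generators of these spaces. Hence
\[
\dim\Sigma=\dim(\cD+\cS),\qquad\dim(\cD+\cS)-\dim\cS=\dim(\Sigma\cap W_d)\approx0 .
\]
By (\ref{t1}), $x(K')$ has codimension $O(\eta)$ in $\F^{V\times\Omega}$. Thus
\[
\log|W_s|=|E||\Omega|\lesssim\dim\cD\le\dim\Sigma\lesssim\log|K_W| ,
\]
and (\ref{t3}) and (\ref{t4}) become
\begin{equation}\label{t5}
\log|K_U\cap T_d|\approx0,\qquad\log|K_U\cap T^*|\lesssim\rho .
\end{equation}
Choose a subspace of $K'$ that $x$ maps isomorphically onto $x(K')$, and apply Lemma \ref{rigid} to it. We obtain a permutation $P$ and a subspace $L'\subseteq\bar K\cap K_P$ of codimension $O(\eta)$ in $K_P$. Let $A$ be the tuple of matrices defined by $P$.

\medskip\noindent\textbf{Squares.} Fix $j$, and consider the vectors $v\in L'$ on which the wires vanish and $z_{j'}=0$ for all $j'\ne j$. By (\ref{eval}), the values $\xi_j(v)$ fill a space of dimension at least $\rk p_j(A)-O(\eta)$. Lift $v$ to $K_U$ and double it. The result lies in $K_U$ and records $\xi_j(v)$, with all its other coordinates zero. It belongs to $T_d$ if $j\ge1$, and to $T^*$ if $j=0$. So (\ref{t5}) gives $\rk p_j(A)=O(\eta)$ for $j\ge1$, and $\rk p_0(A)\lesssim\rho$. Lemma \ref{poly}(b) completes the proof.
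\end{proof}

\begin{theo}\label{converse}
There is an integer $C\ge1$ with the following property. For any $n$ and any functions $f(X_1)$ and $g(X_2)$, put
\[
r=H(T|f,g),\qquad\varepsilon=H(T|f,g,Z_*),\qquad\Delta=H(f)+H(g)+2r-n\gamma .
\]
Then $\Delta\ge0$ and $r\ge(1-\nu)n-C(\Delta+\varepsilon)$.
\end{theo}
\begin{proof}
We have $H(f|g,T)=H(f,T|g)-H(T|g)\le H(f)+r-H(T|X_2)$. Adding the symmetric inequality gives
\begin{equation}\label{align}
0\le H(f|g,T)+H(g|f,T)\le\Delta .
\end{equation}
We will apply Proposition \ref{key} to $F=f(\cdot,\sigma)$ for each value of $\sigma$ and then average. It suffices to show that $\E\eta\le4\Delta+\varepsilon$ and $\E\rho\le r$.

\medskip\noindent\textbf{The $x$-coordinates.} Since $X$ is independent of $T$, and $H(T)=n(\gamma-h)$,
\[
H(f|\sigma)=H(f|T)\le H(f,g)+r-H(T)\le nh-r+\Delta .
\]
The triple $(\sigma,Y,\tau)$ determines $g$ and leaves entropy $nh$ in $T$. So $H(f|\sigma,Y,\tau)\ge nh-r$, and $I(f;Y,\tau|\sigma)\le\Delta$. The triple also determines $x(X)=x(Z)+x(Y)$. Therefore $I(f;x(X)|\sigma)\le\Delta$.

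\medskip\noindent\textbf{The central coordinates.} Multiplying $X$ by an element of $N$ preserves the joint law of $(X,\sigma,Y,\tau,Z_*)$. So $X$ is independent of $(Y,\tau,Z_*)$ given $(\sigma,XN)$. As $T$ and $Y$ determine $X$,
\[
H(X|f,\sigma,XN)=H(X|f,\sigma,XN,Y,\tau,Z_*)\le\varepsilon .
\]
The same argument with $N^*$, and without $Z_*$, gives $H(X|f,\sigma,XN^*)\le r$.

\medskip\noindent\textbf{Translation invariance.} For fixed keys $\sigma,\sigma'$ and $w\in G^n$, let
\[
e(\sigma',w,\sigma)=H\big(f(wX,\sigma')\,|\,f(X,\sigma)\big).
\]
These numbers satisfy $e(\sigma'',w'w,\sigma)\le e(\sigma'',w',\sigma')+e(\sigma',w,\sigma)$.

Suppose that $T=(Z,\sigma)$ and $T'=(Z',\sigma')$ are each uniform, and are coupled so that they have the same ciphertext $\tau$. Take $Y$ uniform and independent of both, and put $X=ZY^{-1}$ and $X'=Z'Y^{-1}$. This gives two samples of the source with the same $X_2$, and $X$ is uniform and independent of $(T,T')$. With $f'=f(X',\sigma')$, (\ref{align}) gives
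\begin{equation}\label{step}
\E\,e(\sigma',Z'Z^{-1},\sigma)=H(f'|f,T,T')\le H(g|f,T)+H(f'|g,T')\le\Delta .
\end{equation}

We use two couplings, both defined letter by letter. For the first, let $\sigma,\sigma'$ be independent and uniform. Choose $(s,s')$ uniformly among the pairs with $s\ne s'$ and $\sigma(s)\ne\sigma'(s')$; such pairs exist because $q\ge3$. Choose $\sigma''$ uniformly subject to $\sigma''(s)=\sigma(s)$ and $\sigma''(s')=\sigma'(s')$. The joint law is invariant under relabeling the domain and the range. Hence each of $(s,\sigma)$, $(s,\sigma'')$, $(s',\sigma'')$ and $(s',\sigma')$ is uniform. Apply (\ref{step}) twice with $Z'=Z$, drawing $Z$ uniformly subject to $S(Z)=s$ and to $S(Z)=s'$ respectively. This gives $\E\,e(\sigma,1,\sigma')\le2\Delta$.

For the second, let $Z,Z',\sigma$ be independent and uniform, and choose $\sigma'$ uniformly subject to $\sigma'(S(Z'))=\sigma(S(Z))$. Then $T'$ is uniform, $\sigma'$ is independent of $\sigma$, and $w=Z'Z^{-1}$ is uniform and independent of $\sigma$. Therefore
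\[
\E\,e(\sigma,w,\sigma)\le\E\,e(\sigma,1,\sigma')+\E\,e(\sigma',w,\sigma)\le3\Delta .\qedhere
\]
\end{proof}

\section{The Optimal Cost and Its Turing Degree}

We can now compute the optimum exactly. The third helper is priced just above the cost of sending the same bit through the first two. This rewards good structures, but by too little to pay for leaving the cut-set bound.

\begin{theo}\label{main}
For every c.e.\ set $\cA$ of positive integers there are an instance with three helpers, a computable real $\gamma'$, a rational $\theta>0$ and a computable sequence $s_1<s_2<\cdots$ such that
\[
\OPT=\gamma'-\theta\sum_{k\in\cA}4^{-s_k}.
\]
The Turing degrees of optimal costs are exactly the c.e.\ degrees. In particular, there is an instance whose optimal cost is not a computable real number.
\end{theo}
\begin{proof}
Take the source constructed above, with $C$ from Theorem \ref{converse} and prices
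\[
c_0=4,\qquad c_1=c_2=1,\qquad c_3=2+1/C .
\]
We claim that $\OPT=\gamma+(1-\nu)/C$.

For the upper bound, use the code of Lemma \ref{ach}, and let the third helper send the $u$ missing bits. The cost per letter is $\gamma+u/(Cn)$. By Theorem \ref{universal}(b), $u/n$ can be made arbitrarily close to $1-\nu$.

For the lower bound, consider any $f,g,f_3$ in Lemma \ref{multi}, and put $\varepsilon'=H(T|f,g,f_3)$. Then $\varepsilon\le\varepsilon'$ and $H(f_3)\ge r-\varepsilon'$. So the bracket in that lemma is at least
\[
H(f)+H(g)+(2+1/C)(r-\varepsilon')+4\varepsilon'\ \ge\ n\gamma+\Delta+\varepsilon+r/C\ \ge\ n\gamma+(1-\nu)n/C .
\]
This proves the claim, and the formula follows with $\gamma'=\gamma+1/C$ and $\theta=4/(\kappa C)$.

The set $\cA$ clearly computes $\OPT$. Conversely, suppose membership in $\cA$ is known below $k$. The rest of the sum is at least $4^{-s_k}$ if $k\in\cA$, and at most $4^{-s_k}/3$ otherwise. So $\OPT$ computes $\cA$. By Lemma \ref{multi}, no other degrees occur.
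\end{proof}

\begin{co}\label{noformula}
\textbf{One Source, No Formula:} For the instance obtained from the halting set, every c.e.\ set of rational lower bounds on $\OPT$ has supremum strictly below $\OPT$. Moreover, $\OPT$ is not the minimum of a computable continuous function over a subset of a finite-dimensional cube defined by finitely many equations and weak inequalities between computable continuous functions.
\end{co}
\begin{proof}
Lower bounds converging to $\OPT$, together with Lemma \ref{multi}, would compute it. For a minimum of the stated kind, compactness lets us verify every true strict lower bound by a finite computation, so such bounds can be enumerated.
\end{proof}

The first statement applies, for example, to all the bounds provable in a sound, effectively axiomatized theory. The second covers every $k$-letter expression in information quantities with computable coefficients, finite auxiliary alphabets, and Markov or decodability constraints. Both $k$ and the alphabets may be chosen for this particular source. It also shows that $\mathcal R$ is not a contra-polymatroid with a computable rank function.

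The third helper can be replaced by a distortion constraint. Keep only the encoders of $X_1$ and $X_2$, and let the terminal reconstruct $T$, with the option of erasing the special bit. Use two distortion measures: the indicator of an error in an unerased entry, and the indicator of an erasure. Let $R(D)$ be the minimum sum rate at distortions $(0,D)$.

\begin{co}\label{two}
For $1-\nu\le D\le1$ we have $R(D)=\gamma-2D$. For $0\le D<1-\nu$ we have
\[
R(D)\ge\gamma-2D+(1-\nu-D)/C .
\]
Hence there is a single finite two-encoder source whose rate-distortion function is not computable and has a corner at a non-computable point.
\end{co}
\begin{proof}
Lemma \ref{ach}, Theorem \ref{universal}(b) and time sharing achieve $\gamma-2D$ on $[1-\nu,1]$. Conversely, codes meeting the distortions in the limit have $\varepsilon=o(n)$ and $r\le nD+o(n)$, by Fano's inequality. Theorem \ref{converse} gives
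\[
H(f)+H(g)\ge n\gamma-2r+\max\{0,\ ((1-\nu)n-r)/C\}-\varepsilon ,
\]
and the right side decreases with $r$. This proves both bounds. The minimum of $R(D)+(2+1/C)D$ on $[0,1]$ is therefore $\gamma+(1-\nu)/C$. This number is not computable when $\cA$ is the halting set, whereas the minimum of a computable function on $[0,1]$ is computable.
\end{proof}

\section{Future Directions}

Once a terminal may ignore some of the sources, the benchmark against which selfish behavior is measured can be a non-computable number. Several questions remain.

\paragraph*{Two Helpers:} One helper gives a single-letter answer, and three can give a non-computable one. Our proof uses the third helper to price the special bit separately from all other bits. We do not know whether a fixed instance with two helpers can have a non-computable optimal cost. Likewise, the distortion measures in Corollary \ref{two} depend on both sources, and the case of one measure for each source is not covered.

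\paragraph*{Which Numbers Occur:} We have determined the degrees of optimal costs, but not the costs themselves. Is every nonnegative real that is the infimum of a computable sequence an optimal cost? This would be the analogue of \cite{HM}. Our construction only places information at a sparse set of digits.

\paragraph*{Small Alphabets and Tractable Demands:} Our alphabets are enormous. It would be useful to know where non-computability begins, and to find classes of partial demands whose rate regions are explicit enough to support a price of anarchy analysis like that of \cite{RRS}.

\end{document}
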